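\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\col}{col}

\title{A unique maximal abstract rigidity matroid in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $n\ge 6$, there is a unique maximal matroid on the edges of $K_n$ in which all copies of $K_6$ are circuits, and that it is an abstract $4$-rigidity matroid. This settles the $4$-dimensional case of Graver's conjecture that the abstract $d$-rigidity matroids on $K_n$ have a unique maximal element, which was known for all $n$ only when $d\le 3$. The rank function is given by the proper $K_6$-sequences of Clinch, Jackson and Tanigawa, and the rank of a closed graph can be read off from its maximal cliques. The proof bounds rank by counts over thin families of clusters, and shows that the best such bound is submodular by placing two vertices at one point. We do not decide whether the maximal matroid equals Whiteley's cofactor matroid.
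\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Abstract $d$-rigidity matroids were introduced by Graver \cite{Graver} to isolate the combinatorial part of generic rigidity. They are ordered by the weak order, in which $M\preceq N$ if every independent set of $M$ is independent in $N$. Graver conjectured that (a) the abstract $d$-rigidity matroids on $K_n$ have a unique maximal element, and (b) this element is the generic rigidity matroid $\cR_d$. He proved both parts for $d\le 2$. Part (b) fails for $d\geq 4$, by examples of Thurston \cite{GSS} and Whiteley \cite{W96}. Whiteley retained part (a) and proposed the $C^{d-2}_{d-1}$-cofactor matroid as the maximal element.

Clinch, Jackson and Tanigawa \cite{CJT1,CJT2} proved Whiteley's version for $d=3$. They worked with the larger class of \emph{$K_{d+2}$-matroids}, in which every copy of $K_{d+2}$ is a circuit, and they showed that the rank function of the maximal $K_5$-matroid is given by proper $K_5$-sequences. The same statements were conjectured in higher dimensions \cite{CJT2,JT24}. For $d\ge4$, part (a) is known when $n\le d+6$ \cite{JT25}; see \cite{DV} for a recent account. Several parallel maximality conjectures, for the rigidity, hyperconnectivity and tensor product matroids, were recently refuted \cite{BT,Tyomkyn}.

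In this paper we prove part (a) for $d=4$ and all $n$, in the stronger form for $K_6$-matroids and with the conjectured rank formula. In the dimensions settled earlier, the maximal matroid was supplied by a matrix. Here we define its rank function by a count and prove the matroid axioms for that count.

The difficulty is the one exhibited in three dimensions by Cheng, Sitharam, Streinu and Sims \cite{CSSS}. A ring of flexible links can imply nonedges although it has no rigid subgraph on five or more vertices. So the closure of a graph cannot be found by merging rigid pieces, and there is no evident way to combine two certificates of dependence. We adapt two ideas from \cite{CSSS}. The first is the \emph{rank-sandwich}, which traps a rank between a lower bound and an inclusion--exclusion count over a thin cover. The count goes back to Dress and to Jackson and Jord\'an \cite{JJ}. The second is the method behind the split-and-glue theorem \cite[Theorem 5]{CSSS}: two vertices are placed at the same point, as in Whiteley's vertex splitting \cite{W90}, and stresses are pushed down to the graph in which they are identified. We apply the second idea to the stresses carried by two different covers. This shows that the best count is submodular.

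\subsection{Organization}
Section \ref{sec:background} lists the results that we quote, and Section \ref{sec:contributions} states our theorems. Section \ref{sec:warmup} proves the upper bound on rank and illustrates it on a ring. Section \ref{sec:stress} attaches a space of stresses to a family of clusters. Sections \ref{sec:tame} and \ref{sec:common} contain the two main steps, and Section \ref{sec:matroid} combines them. Section \ref{sec:open} lists open problems.

\subsection{Background}
\label{sec:background}
Let $V$ be a set of $n\ge6$ vertices, and let $K(X)$ be the edge set of the complete graph on $X\subseteq V$. We identify graphs with their edge sets and put $G[U]=G\cap K(U)$. We use the following results.

\begin{itemize}
\item A matroid on $K(V)$ is an abstract $4$-rigidity matroid if and only if it is a $K_6$-matroid of rank $4n-10$ \cite{Nguyen}. The matroid $\cR_4$ is an example.

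\item A \emph{proper $K_6$-sequence} is a sequence $C_1,\dots,C_k$ of copies of $K_6$ in $K(V)$, each containing an edge that lies in no earlier one. Let $\val(F)$ be the minimum of $|F\cup C_1\cup\dots\cup C_k|-k$ over all such sequences, including the empty one. Every $K_6$-matroid $M$ satisfies $r_M(F)\le\val(F)$ \cite[Lemma 3.3]{CJT2}.

\item Fogelsanger's theorem \cite{Fog} (see also \cite{CrJT}): if a nonempty set of triangles covers every edge an even number of times, and is minimal with this property, then its graph is generically rigid in $\R^3$.

\item Whiteley's theorem on generic pictures \cite{W89}, which is stated in the form we need as Lemma \ref{lem:picture}.
\end{itemize}

\smallskip\noindent\textbf{Notation and Conventions.}
For $X\subseteq V$ put $g(X)=\max\{|X|-4,0\}$ and $\sigma(X)=\binom{g(X)}{2}$. Then
\begin{equation}\label{eq:sigma}
|K(X)|-\sigma(X)=4|X|-10 \ \text{ if } |X|\ge4,\qquad \sigma(X)-\sigma(X-v)=g(X-v)\ \text{ if } v\in X.
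\end{equation}
A \emph{family} $\cX$ is a finite list of subsets of $V$, called \emph{clusters}, each with at least five vertices. We write $V(\cX)$ for their union, $E(\cX)$ for the union of the sets $K(X)$, $\sigma(\cX)$ for the sum of the numbers $\sigma(X)$, and $\cX_v$ for the subfamily of clusters containing $v$.

To \emph{shrink} a family is to replace each cluster by a subset and discard the subsets with fewer than five vertices. Replacing each $X$ by $X\cap U$ gives the shrinking $\cX|_U$. The \emph{meet} $\cA\wedge\cB$ consists of the sets $A\cap B$, with $A\in\cA$ and $B\in\cB$, that have at least five vertices.

\section{Contributions}
\label{sec:contributions}

The following families take the place of the independent $2$-thin covers of \cite{CSSS,JJ}.

\begin{definition}[Loose family]
The \emph{surplus} of a nonempty family $\cX$ is
\[
\eps(\cX)=|V(\cX)|-4-\sum_{X\in\cX}(|X|-4).
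\]
A family is \emph{loose} if all its nonempty subfamilies have surplus at least $0$. It is \emph{strictly loose} if all its subfamilies with two or more clusters have surplus at least $1$.
\end{definition}

Adding a cluster changes the surplus according to
\begin{equation}\label{eq:add}
\eps(\cX+X)=\eps(\cX)+4-|X\cap V(\cX)|.
\end{equation}
Thus two clusters share at most four vertices in a loose family, and at most three in a strictly loose one. Deleting a vertex from a cluster never lowers the surplus, so a shrinking of a loose family is loose. For $F\subseteq K(V)$ define
\[
r(F)=\min\bigl\{\,|F\cup E(\cX)|-\sigma(\cX)\ :\ \cX \text{ is a loose family, possibly empty}\,\bigr\}.
\]

\begin{theorem}[Loose families bound rank]
\label{thm:upper}
For every $F\subseteq K(V)$ and every $K_6$-matroid $M$ on $K(V)$, we have $r_M(F)\le\val(F)\le r(F)$.
\end{theorem}

Theorem \ref{thm:upper} is proved in Section \ref{sec:warmup}. Our main result says that one matroid attains all of these bounds.

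\begin{theorem}[The maximal abstract $4$-rigidity matroid]
\label{thm:main}
The function $r$ is the rank function of an abstract $4$-rigidity matroid $\cM_{K_6}$ on $K(V)$, and $r=\val$. Every $K_6$-matroid $M$ on $K(V)$ satisfies $M\preceq\cM_{K_6}$. In particular, $\cM_{K_6}$ is the unique maximal abstract $4$-rigidity matroid on $K(V)$.
\end{theorem}

\begin{corollary}[Closed graphs and implied nonedges]
\label{cor:closed}
\leavevmode
\begin{enumerate}[(i)]
\item If $F$ is closed in $\cM_{K_6}$, then its maximal cliques with at least five vertices form a strictly loose family $\cX$, and $r(F)=|F|-\sum_{X\in\cX}\binom{|X|-4}{2}$.
\item Every edge in the closure of a graph $F$, but not in $F$, lies in a copy of $K_6$ in that closure.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:main} and Corollary \ref{cor:closed} are proved in Section \ref{sec:matroid}. Part (i) of the corollary is a $4$-dimensional analogue of Dress's formula.

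\begin{remark}
Since $r=\val$, dependence in $\cM_{K_6}$ always has a certificate consisting of at most $\binom n2$ copies of $K_6$. Also, Whiteley's conjecture for $d=4$ is now equivalent to the statement that the $C^2_3$-cofactor matroid has rank function $r$. We do not prove that statement.
\end{remark}

The content of Theorem \ref{thm:main} is the submodularity of $r$. We derive it from two results about the following class of families.

\begin{definition}[Tame family]
A \emph{leaf} of a family is a cluster with at most four vertices that lie in other clusters of the family. A loose family is \emph{tame} if each nonempty subfamily $\cC$ that has no leaf satisfies $2\eps(\cC)\ge|\cC|-2$.
\end{definition}

Shrinking cannot create shared vertices or lower the surplus, so a shrinking of a tame family is tame.

\begin{theorem}[Optimal families can be chosen tame]
\label{thm:tame}
For every $F$, the minimum defining $r(F)$ is attained by a tame family.
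\end{theorem}

In Section \ref{sec:stress} we attach to each family $\cX$ a vector space $S_\cX$ of stresses supported on $E(\cX)$. Its dimension is $\sigma(\cX)$ when $\cX$ is loose.

\begin{theorem}[Common stresses of tame families]
\label{thm:common}
If $\cA$ and $\cB$ are tame, then $S_\cA\cap S_\cB=S_{\cA\wedge\cB}$.
\end{theorem}

Theorems \ref{thm:tame} and \ref{thm:common} are proved in Sections \ref{sec:tame} and \ref{sec:common}, respectively.

\section{Warm-up: the upper bound and a ring}
\label{sec:warmup}

Here we prove Theorem \ref{thm:upper}.

\begin{lemma}[Loose families yield proper sequences]
\label{lem:shell}
If $\cX$ is loose, then $E(\cX)$ contains a proper $K_6$-sequence of length $\sigma(\cX)$.
\end{lemma}

\begin{proof}
We use induction on $|V(\cX)|$. Clusters of size five contribute nothing and may be discarded, and we may assume that some cluster remains. Looseness gives
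\[
\sum_{v\in V(\cX)}\ \sum_{X\in\cX_v}\frac{|X|-4}{|X|}=\sum_{X\in\cX}(|X|-4)<|V(\cX)|.
\]
Each fraction is at least $1/3$, so some $v\in V(\cX)$ lies in at most two clusters. By induction, take a proper sequence of length $\sigma(\cX|_{V-v})$ in $E(\cX|_{V-v})$.

For each $X\in\cX_v$ choose a $4$-set $T_X\subseteq X-v$ that contains all vertices, other than $v$, that $X$ shares with the other cluster of $\cX_v$. There are at most three such vertices. For each $u\in (X-v)\setminus T_X$, append $K(T_X+u+v)$ to the sequence. Its edge $uv$ is new. We have appended $g(X-v)$ terms for each $X\in\cX_v$, so the total length is $\sigma(\cX)$ by \eqref{eq:sigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The first inequality is quoted in Section \ref{sec:background}. By Lemma \ref{lem:shell}, $\val(F)\le|F\cup E(\cX)|-\sigma(\cX)$ for every loose $\cX$.
\end{proof}

\begin{remark}[A ring]
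Take disjoint triples $T_1,\dots,T_m$ with $m\ge11$, and let $\cX$ consist of the clusters $T_i\cup T_{i+1}$, with indices modulo $m$. This family is strictly loose and $|E(\cX)|=12m$, so $r(E(\cX))\le11m$. A generic ring of $m$ hinged bodies in $\R^4$ has $m-10$ internal degrees of freedom \cite{Tay,W88}, so the $\cR_4$-rank of $E(\cX)$ is $11m$. The sandwich closes and $r(E(\cX))=11m<4\cdot 3m-10$. Every vertex of this flexible graph lies in two clusters, so ``two'' cannot be replaced by ``one'' in the proof above.
\end{remark}

\section{Stress spaces of families}
\label{sec:stress}

Fix generic vectors $p_u\in\R^4$ for $u\in V$. For $X\subseteq V$ let
\[
D_X=\Bigl\{\lambda\in\R^V:\ \lambda \text{ is supported on } X \text{ and } \textstyle\sum_u\lambda(u)p_u=0\Bigr\}.
\]
Then $\dim D_X=g(X)$ and $D_X\cap D_Y=D_{X\cap Y}$. Every nonzero vector of $D_V$ has at least five nonzero entries.

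Let $S_X$ be the space of skew-symmetric $V\times V$ matrices whose columns lie in $D_X$. It is spanned by the matrices $\lambda\wedge\mu=\lambda\mu^{T}-\mu\lambda^{T}$ with $\lambda,\mu\in D_X$. It has dimension $\sigma(X)$, and its members are supported on $K(X)$. These are the stresses of $K(X)$ in Kalai's hyperconnectivity matroid \cite{Kalai}. For a family $\cX$, put $S_\cX=\sum_{X\in\cX}S_X$.

\begin{lemma}[Whiteley \cite{W89}]
\label{lem:picture}
If $\cX$ is loose, then the sum $\sum_{X\in\cX}D_X$ is direct.
\end{lemma}

Whiteley's theorem says that the incidence equations of a generic picture in $\R^3$ are independent if and only if every nonempty set of $i$ incidences, involving $a$ vertices and $b$ faces, has $i\le a+4b-4$. With the clusters as faces, this count is looseness, and a dependence among the equations is a linear relation among the spaces $D_X$. Rescaling the vectors $p_u$ does not affect directness.

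\begin{lemma}[Components of a stress]
\label{lem:comp}
Let $\cX$, $\cA$ and $\cB$ be loose.
\begin{enumerate}[(i)]
\item Each $\omega\in S_\cX$ has a unique expression $\omega=\sum_X\omega_X$ with $\omega_X\in S_X$, and the column spaces satisfy $\col\omega_X\subseteq\col\omega$. In particular $\dim S_\cX=\sigma(\cX)$.
\item For $U\subseteq V$, we have $S_\cX\cap S_U=S_{\cX|_U}$.
\item $S_{\cA\wedge\cB}$ is a subspace of $S_\cA\cap S_\cB$ of dimension $\sigma(\cA\wedge\cB)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega=\sum\omega_X$, and fix $X\in\cX$ and $y\in\R^V$. By Lemma \ref{lem:picture} there is $y'$ such that $y'-y$ is orthogonal to $D_X$ and $y'$ is orthogonal to $D_Y$ for all other clusters $Y$. Then $\omega y'=\omega_Xy$. So $\col\omega_X\subseteq\col\omega$, and taking $\omega=0$ gives uniqueness. If also $\omega\in S_U$, then $\col\omega_X\subseteq D_X\cap D_U=D_{X\cap U}$, which gives (ii). For (iii), apply (i) to $\cA$ and to each $\cB|_A$.
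\end{proof}

For any family $\cP$, loose or not, define its \emph{value} at $F$ to be $|F\cup E(\cP)|-\dim S_\cP$. For loose families this is the quantity minimized in $r(F)$.

\begin{lemma}[Merging clusters]
\label{lem:merge}
For every family $\cP$ and every $F$, there is a strictly loose family $\cX$ such that each cluster of $\cP$ lies in a cluster of $\cX$ and the value of $\cX$ is at most that of $\cP$. Hence $r(F)\le|F\cup E(\cP)|-\dim S_\cP$.
\end{lemma}

\begin{proof}
Suppose that $\cP$ is not strictly loose. Let $\cY$ be a minimal subfamily with $|\cY|\ge2$ and $\eps(\cY)\le0$, and put $U=V(\cY)$. It suffices to show that replacing $\cY$ by the single cluster $U$ does not raise the value, since this lowers the number of clusters.

First, $\sum_{Y\in\cY}D_Y=D_U$. To see this, pick $X\in\cY$. By \eqref{eq:add} and minimality, $X$ shares at least $4-\eps(\cY)$ vertices with the other clusters of $\cY$. Delete $-\eps(\cY)$ of these vertices from $X$, and discard $X$ if only four vertices remain. The result is a loose family with vertex set $U$ and surplus $0$. By Lemma \ref{lem:picture} its spaces span a space of dimension $|U|-4=\dim D_U$.

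Next let $J=K(U)\setminus(F\cup E(\cP))$ be the set of new edges. We claim that $S_U$ projects onto the coordinates indexed by $J$. Otherwise there is a nonzero skew-symmetric $U\times U$ matrix $Z$, supported on $J$, with $\lambda^TZ\mu=0$ for all $\lambda,\mu\in D_U$. A vector in $\R^U$ that is orthogonal to $D_U$ has the form $u\mapsto\langle a,p_u\rangle$, so it is zero if it vanishes on a cluster. For $Y\in\cY$ and $\mu\in D_Y$, the vector $Z\mu$ is orthogonal to $D_U$ and vanishes on $Y$. Thus $Z\mu=0$, and so $ZD_U=0$. Now row $u$ of $Z$ is orthogonal to $D_U$ and vanishes on a cluster containing $u$. Hence $Z=0$, a contradiction.

Every member of $S_\cP$ vanishes on $J$. Therefore $\dim(S_\cP+S_U)\ge\dim S_\cP+|J|$, as required.
\end{proof}

\section{Optimal families are tame}
\label{sec:tame}

Here we prove Theorem \ref{thm:tame}. Fix $F$. By Lemma \ref{lem:merge}, some strictly loose family has value $r(F)$. Among these choose $\cX$ so that the number of $5$-sets contained in clusters is as large as possible, and call it \emph{saturated} for $F$. Put $G=F\cup E(\cX)$.

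\begin{lemma}[Saturated families are underbraced]
\label{lem:sat}
If $|U|\ge5$ and $U$ lies in no cluster of $\cX$, then
\[
|G[U]|-\sigma(\cX|_U)<4|U|-10.
\]
In particular, every clique of $G$ with at least five vertices lies in a cluster.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:comp}(ii) and \eqref{eq:sigma}, adding the cluster $U$ changes the value by
\[
\bigl(|K(U)|-|G[U]|\bigr)-\bigl(\sigma(U)-\sigma(\cX|_U)\bigr)=4|U|-10-|G[U]|+\sigma(\cX|_U).
\]
Suppose that this is at most $0$. Lemma \ref{lem:merge} then gives a strictly loose family of value $r(F)$ whose clusters contain $U$ and all clusters of $\cX$. Some $5$-subset of $U$ lies in no cluster of $\cX$: otherwise, as clusters share at most three vertices, they would all lie in the same cluster. This contradicts the choice of $\cX$. The last statement follows from \eqref{eq:sigma}, because $\sigma(\cX|_U)=\dim S_{\cX|_U}\le\sigma(U)$.
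\end{proof}

\begin{lemma}[Surplus around a vertex]
\label{lem:star}
If $\cC\subseteq\cX_v$ and $|\cC|\ge2$, then $2\eps(\cC)\ge|\cC|$.
\end{lemma}

\begin{proof}
We use induction on $|\cC|$. Suppose that $\cC$ splits into nonempty subfamilies $\cC_1,\cC_2$ whose vertex sets meet only in $v$. Then $\eps(\cC)=\eps(\cC_1)+\eps(\cC_2)+3$ and $2\eps(\cC_i)\ge|\cC_i|-1$, which is enough. So we may assume that $G[N]$ is connected, where $N=V(\cC)-v$.

Let $\cY$ consist of the sets $X\cap N$ with $X\in\cX_v$ and $|X\cap N|\ge4$. Two members of $\cY$ share at most two vertices. A cluster that avoids $v$ has at most three vertices in $N$. Otherwise four of them, together with $v$, would form a clique of $G$, which by Lemma \ref{lem:sat} lies in a second cluster sharing four vertices with the first. Hence Lemma \ref{lem:sat}, applied to $W+v$, gives the following. If $W\subseteq N$, $|W|\ge4$, and $W+v$ lies in no cluster, then
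\begin{equation}\label{eq:link}
|G[W]|-\sum_{Y\in\cY}\sigma\bigl((Y\cap W)+v\bigr)\le3|W|-7.
\end{equation}

For each $Y\in\cY$, take the $\binom{|Y|-1}{2}$ triangles of $K(Y)$ through one chosen vertex. They form a basis of the binary cycle space of $K(Y)$. We claim that all these triangles together are linearly independent. If not, take a minimal dependent set of them, with vertex set $W$. It uses triangles from two members of $\cY$, so $|W|\ge4$ and $W+v$ lies in no cluster. By Fogelsanger's theorem, $G[W]$ has rank $3|W|-6$ in $\cR_3$.

On the other hand, place $W$ generically in $\R^3$. The equilibrium stresses of $K(Y\cap W)$ form a space of dimension $\sigma((Y\cap W)+v)$. Their symmetric stress matrices have columns in the space of affine dependencies of $Y\cap W$. These spaces of dependencies are independent, by Lemma \ref{lem:picture} applied to homogeneous coordinates, since the sets $Y\cap W$ with at least five vertices form a shrinking of $\cX$. As in Lemma \ref{lem:comp}(i), the stress spaces are then independent. So the $\cR_3$-rank of $G[W]$ is at most the left side of \eqref{eq:link}. This contradiction proves the claim.

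The cycle space of $G[N]$ has dimension $|G[N]|-|N|+1$. Combining the claim with \eqref{eq:link} for $W=N$ gives
\[
3|N|-7\ \ge\ |N|-1+\sum_{Y\in\cY}\left[\binom{|Y|-1}{2}-\binom{|Y|-3}{2}\right]\ =\ |N|-1+\sum_{Y\in\cY}(2|Y|-5).
\]
Keep only the terms $Y=X-v$ with $X\in\cC$. We obtain $2(|N|-3)\ge2\sum_{X\in\cC}(|X|-4)+|\cC|$, which is the desired inequality.
\end{proof}

The last step distributes a count over the vertices, in the spirit of the rank contributions of \cite{JJV}.

\begin{proof}[Proof of Theorem \ref{thm:tame}]
We show that a saturated family $\cX$ is tame. Let $\cC$ be a nonempty subfamily with no leaf, and put $U=V(\cC)$ and $\cU=\cX|_U$. Then $|\cC|\ge2$, the set $U$ lies in no cluster, $\cC\subseteq\cU$, and $\eps(\cU)\le\eps(\cC)$. For $v\in U$ put
\[
e(v)=\deg_{G[U]}(v)-3-\sum_{X\in\cU_v}g(X).
\]
Since $\deg_{G[U]}(v)+1\ge|V(\cU_v)|$, we have $e(v)\ge\eps(\cU_v)\ge0$. Also $\sum_ve(v)=2|G[U]|-3|U|-\sum_{X\in\cU}g(X)(g(X)+4)$, and therefore
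\[
\tfrac12\sum_{v\in U}e(v)-\tfrac52\eps(\cU)=|G[U]|-\sigma(\cU)-(4|U|-10).
\]
The right side is negative by Lemma \ref{lem:sat}. If $v$ lies in at least two clusters of $\cC$, then Lemma \ref{lem:star} gives $2\eps(\cU_v)\ge|\cU_v|\ge|\cC_v|$, because shrinking does not lower the surplus. Each cluster of $\cC$ has at least five such vertices. Thus
\[
5\eps(\cC)\ge5\eps(\cU)>\sum_{v\in U}e(v)\ge\tfrac52|\cC|. \qedhere
\]
\end{proof}

\section{Common stresses of two tame families}
\label{sec:common}

Here we prove Theorem \ref{thm:common}. Call a pair $(\cA,\cB)$ of tame families \emph{bad} if some $\omega\in S_\cA\cap S_\cB$ lies outside $S_{\cA\wedge\cB}$, and call such an $\omega$ a \emph{witness}. Suppose that bad pairs exist. Throughout this section, $V$ is a smallest vertex set that carries one.

The argument has three parts. We first enlarge the clusters until both families satisfy a stronger count. We then shrink them, and find a vertex $v$ that lies in at most three clusters in total. Finally we move $v$ onto a neighbor and compare with the pair in which the two vertices are identified.

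Two facts follow from Lemma \ref{lem:comp}(ii). Both families of a bad pair have at least two clusters. Also, \emph{no witness has a zero row}: if row $v$ were zero, then the witness would lie in $S_{V-v}$, and $(\cA|_{V-v},\cB|_{V-v})$ would be bad. In particular $V(\cA)=V(\cB)=V$.

\subsection{Reduced families}

Put $w(X)=2|X|-7$, and for a nonempty family $\cC$ put
\[
\tau(\cC)=w(V(\cC))-\sum_{X\in\cC}w(X)=2\eps(\cC)-|\cC|+1.
\]
If every subfamily with at least two clusters has $\tau\ge-1$, then the family is tame.

\begin{definition}[Reduced family]
A family $\cX$ with at least two clusters is \emph{reduced} if $\tau(\cX)\ge-1$ and $\tau(\cC)\ge1$ for every subfamily $\cC$ with $2\le|\cC|<|\cX|$. A \emph{tight pair} is a family of two clusters that share exactly four vertices. These four vertices form its \emph{hinge}.
\end{definition}

A reduced family is tame, and it is either strictly loose or a tight pair. None of its clusters contains another, so none equals $V$. A shrinking of a reduced family is reduced if at least two clusters remain.

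\begin{lemma}[Passing to reduced families]
\label{lem:reduced}
There is a bad pair on $V$ in which both families are reduced.
\end{lemma}

\begin{proof}
Let $(\cA,\cB)$ be bad, with witness $\omega$. We first find a reduced family $\cA'$ such that each cluster of $\cA$ lies in a cluster of $\cA'$. If $\cA$ has a leaf $R$, take $\cA'=\{R,V(\cA-R)\}$. Otherwise $\tau(\cA)\ge-1$ by tameness. In that case, as long as some proper subfamily $\cC$ with $|\cC|\ge2$ has $\tau(\cC)\le0$, replace it by the single cluster $V(\cC)$. Each replacement adds $-\tau(\cC)\ge0$ to the value of $\tau$ on the whole family and leaves at least two clusters. So the process ends with a reduced family $\cA'$.

Suppose that $(\cA',\cB)$ is not bad. Since $S_\cA\subseteq S_{\cA'}$, we get $\omega\in S_{\cA'\wedge\cB}$. Fix $U\in\cA'$. By the uniqueness in Lemma \ref{lem:comp}(i), the component $\omega_U$ lies both in $S_{\cA|_U}$ and in $S_{\cB|_U}$. These two families are tame and $U\ne V$, so $\omega_U\in S_{\cA\wedge\cB}$ by the minimality of $V$. Summing over $U$ contradicts the choice of $\omega$. Hence $(\cA',\cB)$ is bad. Now treat $\cB$ in the same way.
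\end{proof}

Among the bad pairs of reduced families on $V$, fix one $(\cA,\cB)$ for which the sum of all cluster sizes is least. Fix also a witness $\omega=\sum_A\omega_A=\sum_B\omega_B$.

\begin{lemma}[Clusters are large]
\label{lem:large}
The following hold, as do the statements with $\cA$ and $\cB$ exchanged.
\begin{enumerate}[(i)]
\item For each $A\in\cA$ and $u\in A$, row $u$ of $\omega_A$ is nonzero. In particular $|A|\ge6$.
\item If $\cB$ is not a tight pair, then every $A\in\cA$ has $|A|\ge7$.
\end{enumerate}
\end{lemma}

\begin{proof}
If row $u$ of $\omega_A$ were zero, then $\omega$ would remain a witness after shrinking $A$ to $A-u$. This contradicts minimality and proves (i), for every witness. It follows that no $A\in\cA$ lies in a cluster of $\cB$, since otherwise $\omega-\omega_A$ would be a witness with a zero component.

For (ii), suppose that $\cB$ is strictly loose and $|A|=6$. Then $\dim D_A=2$ and $\omega_A$ is a nonzero skew-symmetric matrix, so $D_A=\col\omega_A\subseteq\col\omega\subseteq\sum_BD_B$. Let $T$ be a $5$-subset of $A$. If $T$ lay in no cluster of $\cB$, then $\cB+T$ would be loose by \eqref{eq:add}, and $0\ne D_T\subseteq\sum_BD_B$ would contradict Lemma \ref{lem:picture}. So every $5$-subset of $A$ lies in a cluster of $\cB$. These clusters share at most three vertices, so one of them contains $A$, a contradiction.
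\end{proof}

\subsection{A vertex in few clusters}

\begin{lemma}[Choice of vertex]
\label{lem:vertex}
After possibly exchanging $\cA$ and $\cB$, there is a vertex $v$ with $|\cA_v|=1$ such that either $|\cB_v|=1$, or $|\cB_v|=2$ and $\cB$ is strictly loose.
\end{lemma}

\begin{proof}
Every vertex lies in a cluster of each family. For $\cX\in\{\cA,\cB\}$, the inequality $\tau(\cX)\ge-1$ says that
\begin{equation}\label{eq:avg}
\sum_{v\in V}\ \sum_{X\in\cX_v}\frac{2|X|-7}{|X|}\le2|V|-6.
\end{equation}

Suppose that neither family is a tight pair. By Lemma \ref{lem:large}(ii), every fraction in \eqref{eq:avg} is at least $1$. Adding the two inequalities gives a vertex in at most three clusters in total, as required.

Suppose that $\cA$ is a tight pair with hinge $H$, and that $\cB$ is strictly loose. For $\cX=\cB$, every fraction is at least $5/6$. The vertices of $H$ contribute at least $10/3$ to \eqref{eq:avg}, so the others contribute less than $2(|V|-4)$. Hence some $v\notin H$ lies in at most two clusters of $\cB$, and $|\cA_v|=1$.

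Finally suppose that both families are tight pairs, with hinges $H$ and $H'$. A vertex outside $H\cup H'$ has the required property, so assume that $V=H\cup H'$. The two cluster sizes in each family add up to $|V|+4\le12$. So $|V|=8$, and each cluster consists of one hinge and two vertices of the other. The space $D_V$ is the graph of a generic isomorphism between $\R^H$ and $\R^{H'}$. Thus we can identify $D_V$ with $\R^4$ so that the spaces $D_A$ are $\langle e_1,e_2\rangle$ and $\langle e_3,e_4\rangle$, while the spaces $D_B$ are a generic pair of complementary planes. The four bivectors
\[
e_1\wedge e_2,\qquad e_3\wedge e_4,\qquad (e_1+e_3)\wedge(e_2+e_4),\qquad (e_1+2e_3)\wedge(e_2+3e_4)
\]
are linearly independent, so the same holds generically. Hence $S_\cA\cap S_\cB=0$, and the pair is not bad.
\end{proof}

\subsection{Placing two vertices at one point}

\begin{proof}[Proof of Theorem \ref{thm:common}]
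Take $v$ as in Lemma \ref{lem:vertex}, with $\cA_v=\{Q\}$. Let $\lambda\neq 0$ be row $v$ of $\omega$. The diagonal of $\omega$ is zero, so $\lambda\in D_{Q-v}$.

Suppose that $\cB_v=\{P\}$. Then $\lambda\in D_{(Q\cap P)-v}$, so $|Q\cap P|\ge6$ and there is $\mu\in D_{Q\cap P}$ with $\mu(v)=1$. The matrix $\omega-\mu\wedge\lambda$ is a witness whose row $v$ is zero, which is impossible. Hence $\cB_v=\{P_1,P_2\}$ and $\cB$ is strictly loose. In particular
\begin{equation}\label{eq:hinge}
|(P_1\cap P_2)-v|\le2.
\end{equation}

\emph{Choice of a neighbor.}
By Lemma \ref{lem:large}(i), $\lambda=\lambda_1+\lambda_2$ with $0\ne\lambda_j\in D_{P_j-v}$. Each $\lambda_j$ has at least five nonzero entries, and those outside $P_1\cap P_2$ are also entries of $\lambda$. By \eqref{eq:hinge}, at least six vertices of $Q$ therefore lie in exactly one of $P_1,P_2$. Choose such a vertex $x$. If $\cA$ is a tight pair, choose $x$ outside its hinge. Label the clusters so that $x\in P_1\setminus P_2$.

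\emph{The contracted pair.}
Let $\cA'$ and $\cB'$ be obtained by identifying $v$ with $x$. Thus $Q$, $P_1$ and $P_2$ become $Q-v$, $P_1-v$ and $P_2-v+x$, and no other cluster changes. The family $\cA'$ is a shrinking of $\cA$, so it is tame. Consider a subfamily of $\cB$ with at least two clusters. If it contains $P_1$, then its value of $\tau$ is unchanged. If not, then it is a proper subfamily and has $\tau\ge1$. Its union loses at most one vertex, so afterwards $\tau\ge-1$. Hence $\cB'$ is tame. By the minimality of $V$ and Lemma \ref{lem:comp},
\begin{equation}\label{eq:ind}
\dim(S_{\cA'}+S_{\cB'})=\sigma(\cA')+\sigma(\cB')-\sigma(\cA'\wedge\cB').
\end{equation}

Let $\cZ$ consist of the sets $A\cap P_2$ with $A\in\cA_x-Q$ that have at least five vertices. These sets contain neither $v$ nor $x$. We now compare the intersections before and after the identification. The set $Q\cap P_1$ loses $v$. The set $Q\cap P_2$ exchanges $v$ for $x$. Each $A\cap P_2$ with $A\in\cA_x-Q$ gains $x$. No other intersection changes. So by \eqref{eq:sigma} and \eqref{eq:ind},
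\begin{equation}\label{eq:target}
\sigma(\cA)+\sigma(\cB)-\sigma(\cA\wedge\cB)=\dim(S_{\cA'}+S_{\cB'})+\ell,
\end{equation}
where
\[
\ell=g(Q-v)+g(P_1-v)-g\bigl((Q\cap P_1)-v\bigr)+\sum_{Z\in\cZ}g(Z).
\]

\emph{The space $L=D_{Q-v}+D_{P_1-v}+\sum_{Z\in\cZ}D_Z$ has dimension $\ell$.}
The first two summands span a subspace of $D_Y$, where $Y=(Q\cup P_1)-v$, and the dimension of this subspace is given by the first three terms of $\ell$. By Lemma \ref{lem:picture}, it remains to show that $\cZ+Y$ is loose. The family $\cZ$ is loose, being a shrinking of $\cA$. Let $\cC\subseteq\cZ$ be nonempty, with $W=V(\cC)$. Then $x$ lies in two clusters of $\cA$, so $\cA$ is strictly loose by the choice of $x$. The cluster $Q$ and the sets $Z+x$ with $Z\in\cC$ form a shrinking of a subfamily of $\cA$, so they have surplus at least $1$. This says that
\[
|W\setminus Q|\ \ge\ \sum_{Z\in\cC}(g(Z)+1)+1\ \ge\ \sum_{Z\in\cC}g(Z)+2.
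\]
Since $W\subseteq P_2-v$, at most two vertices of $W$ lie in $P_1$, by \eqref{eq:hinge}. Thus $|W\setminus Y|\ge\sum_{Z\in\cC}g(Z)$, which says that $\eps(\cC+Y)\ge0$.

\emph{The coincident position.}
Move $p_v$ to $p_x$, and write $D^0_X$ and $S^0_X$ for the resulting spaces. Each cluster $X$ still has four vertices whose vectors form a basis of $\R^4$. So $S_X$ has a basis whose entries are rational functions of $p$, regular at the new position, where they give a basis of $S^0_X$. Therefore
\[
\dim(S_\cA+S_\cB)\ge\dim S^0,\qquad\text{where } S^0=\sum_{A\in\cA}S^0_A+\sum_{B\in\cB}S^0_B.
\]
Let $\pi:\R^V\to\R^{V-v}$ send $e_v$ to $e_x$ and fix the other unit vectors. It maps each $D^0_X$ onto the space $D_{X'}$ of the corresponding contracted cluster $X'$. Hence the map $\eta\mapsto\pi\eta\pi^T$ sends $S^0$ onto $S_{\cA'}+S_{\cB'}$.

Put $b=e_v-e_x$. This map annihilates $b\wedge\nu$ for every $\nu$, and we claim that $b\wedge\nu\in S^0$ for every $\nu\in L$. For $\nu\in D_{Q-v}$ or $\nu\in D_{P_1-v}$, this holds because $b$ lies in both $D^0_Q$ and $D^0_{P_1}$. Now let $\nu\in D_Z$, where $Z=A\cap P_2\in\cZ$. Choose $\mu$ supported on $Z$ with $\sum_u\mu(u)p_u=-p_x$. Then $e_v+\mu\in D^0_{P_2}$ and $e_x+\mu\in D^0_A$, so
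\[
b\wedge\nu=(e_v+\mu)\wedge\nu-(e_x+\mu)\wedge\nu\ \in\ S^0_{P_2}+S^0_A.
\]
This proves the claim. For $\nu\in L$, row $v$ of $b\wedge\nu$ is $\nu$, so these matrices form a space of dimension $\ell$.

It follows that $\dim(S_\cA+S_\cB)\ge\dim(S_{\cA'}+S_{\cB'})+\ell$. By \eqref{eq:target}, this gives $\dim(S_\cA\cap S_\cB)\le\sigma(\cA\wedge\cB)$. Lemma \ref{lem:comp}(iii) now shows that $(\cA,\cB)$ is not bad. This contradiction proves the theorem.
\end{proof}

\section{The maximal matroid}
\label{sec:matroid}

Here we prove Theorem \ref{thm:main} and Corollary \ref{cor:closed}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $r$ is integer valued and nondecreasing. The empty family gives $r(F)\le|F|$, and Theorem \ref{thm:upper} gives $r(F)\ge r_{\cR_4}(F)\ge0$.

For submodularity, let $F_1,F_2\subseteq K(V)$. By Theorem \ref{thm:tame}, choose tame families $\cX_i$ attaining $r(F_i)$, and put $G_i=F_i\cup E(\cX_i)$. Theorem \ref{thm:common} and Lemma \ref{lem:comp} give
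\[
\dim(S_{\cX_1}+S_{\cX_2})=\sigma(\cX_1)+\sigma(\cX_2)-\sigma(\cX_1\wedge\cX_2).
\]
Apply Lemma \ref{lem:merge} to the union of the two families and to their meet, noting that $E(\cX_1\wedge\cX_2)\subseteq G_1\cap G_2$. We get
\begin{align*}
r(F_1\cup F_2)&\le|G_1\cup G_2|-\sigma(\cX_1)-\sigma(\cX_2)+\sigma(\cX_1\wedge\cX_2),\\
r(F_1\cap F_2)&\le|G_1\cap G_2|-\sigma(\cX_1\wedge\cX_2).
\end{align*}
The right sides add up to $r(F_1)+r(F_2)$. So $r$ is the rank function of a matroid $\cM_{K_6}$.

By Theorem \ref{thm:upper}, every $K_6$-matroid $M$ satisfies $M\preceq\cM_{K_6}$. This applies in particular to $\cR_4$. For $|U|\ge6$, the family $\{U\}$ gives $r(K(U))\le4|U|-10$, and comparison with $\cR_4$ gives equality. So $\cM_{K_6}$ has rank $4n-10$ and each copy of $K_6$ is dependent. Each proper subgraph of a copy of $K_6$ is independent in $\cR_4$, and hence in $\cM_{K_6}$. Thus $\cM_{K_6}$ is an abstract $4$-rigidity matroid. Finally, Theorem \ref{thm:upper} with $M=\cM_{K_6}$ gives $r\le\val\le r$.
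\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
If a loose family $\cX$ attains $r(F)$, then $r(F\cup E(\cX))\le r(F)$. So $E(\cX)$ lies in the closure of $F$.

For (i), take $\cX$ saturated for $F$. Then $E(\cX)\subseteq F$, and by Lemma \ref{lem:sat} the clusters are exactly the maximal cliques of $F$ with at least five vertices. The formula is the value of $\cX$.

For (ii), let $e\notin F$ satisfy $r(F+e)=r(F)$, and let $\cX$ attain $r(F+e)$. Discarding the clusters of size five does not raise the value, so assume that there are none. If $e\notin E(\cX)$, then $\cX$ would show that $r(F)\le r(F+e)-1$. So $e$ lies in a cluster with at least six vertices, and this cluster is a clique in the closure of $F$.
\end{proof}

\section{Open problems}
\label{sec:open}

\begin{itemize}
\item Decide whether $\cM_{K_6}$ is the $C^2_3$-cofactor matroid. This is what remains of Whiteley's conjecture in dimension four. It is not known to us whether $\cM_{K_6}$ is linearly representable.

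\item Decide whether there is a unique maximal abstract $d$-rigidity matroid for $d\ge5$. Our proof uses $d=4$ in the counts of Lemmas \ref{lem:shell} and \ref{lem:vertex}, in the appeal to Fogelsanger's theorem, and in the use of \eqref{eq:hinge}.

\item Determine whether Theorem \ref{thm:common} holds for all strictly loose families, in dimension four or in general.

\item Dependence in $\cM_{K_6}$ has short certificates. Find short certificates for independence, or a polynomial-time algorithm that computes $r$.
\end{itemize}

\end{document}
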